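\documentclass{article}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\pa}{\partial}
\newcommand{\gl}{\lambda}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{The spectrum of the Poincar\'e operator in a generic convex container}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In an ellipsoid, the Poincar\'e operator of a uniformly rotating fluid has a basis of polynomial eigenvectors, the inertial modes. We show that the opposite happens in a typical container. In a Baire-generic smooth strictly convex container of revolution, this operator has no non-zero eigenvalue, so that its spectrum is purely continuous apart from the geostrophic flows. In a generic smooth strictly convex container without symmetry, it has no smooth eigenvector with a non-zero eigenvalue. No assumption is made on the ray dynamics. The main tool is the holomorphic continuation, with respect to the shape of the container, of an eigenvalue that would survive all deformations.
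\end{abstract}

\section{Introduction}

A homogeneous fluid filling a rotating container $D$, such as a planetary core or a laboratory tank, oscillates under the action of the Coriolis force. Let the vorticity of the basic rotation be the vertical unit vector $e_3$. Small disturbances then obey
\begin{equation}
u_t+e_3\wedge u=-\nabla\psi,\qquad \dv u=0,\qquad u\cdot n|_{\pa D}=0,
\end{equation}
where $n$ is the outer unit normal. The finite-energy solutions of the form $\mathrm e^{i\gl t}u(x)$ with $\gl\ne0$ are the inertial modes. Much of the theory of rotating fluids consists in expanding a flow in these modes \cite{Gr}.

This procedure is justified in an ellipsoid. Bryan \cite{Br} computed the modes of spheroids. Backus and Rieutord \cite{BR} and Ivers \cite{Iv} proved that, in any ellipsoid, polynomial modes and steady flows form a complete set. Colin de Verdi\`ere and Vidal \cite{CV} explained this by a commuting differential operator, and they found the asymptotic distribution of the eigenvalues. However, the pressure of a mode solves a hyperbolic equation with a condition on the whole boundary, and no general principle provides solutions of such a problem. Stewartson and Rickard \cite{SR} met singularities in a thin spherical shell. Computations in shells show waves focusing on attractors and hardly any regular mode \cite{RGV}. These works suggest that inertial modes are an accident of special geometries.

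Rigorous results in this direction mostly concern two-dimensional models, in planar domains \cite{Ra,DWZ,JW} or on closed surfaces \cite{CS,DZ}. They describe the frequencies at which the rays satisfy a dynamical hypothesis, usually the Morse--Smale condition. In three dimensions, the rays define a contact map of a three-manifold, and one cannot expect to describe it for all frequencies. Moreover, attractors alone do not rule out embedded eigenvalues \cite{Wa}. To our knowledge, no smooth bounded three-dimensional container was known to be free of modes, or even of smooth modes.

In this paper, we prove that a generic convex container of revolution has no inertial mode at all, and that a generic convex container has no smooth one. For containers without symmetry we do not exclude non-smooth modes, but we show that they must satisfy exact constraints. The proof compares two rates: the rate at which an eigenvalue moves when the container is deformed, and the rate at which the frequency of a short wave moves. If they differ, a persistent eigenvalue is holomorphic in the shape. Its eigenvector is then too insensitive to fine corrugations of the wall, which must radiate waves.

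Several ideas come from the theory of Schr\"odinger operators. The use of Baire category to remove eigenvalues is due to Gordon \cite{Go}, del Rio, Makarov and Simon \cite{dRMS} and Simon \cite{Si}. The generic disappearance of embedded eigenvalues was proved in other settings in \cite{CdV,AHS}. Our positivity estimate is modelled on that of Mourre \cite{Mo}, and the complex deformations on those of Aguilar and Combes \cite{AC}. In contrast with \cite{CdV,AHS,Wa}, we have no limiting absorption principle at our disposal.

\section{Poincar\'e operator in convex containers}

\subsection{Some generalities}

A \emph{container} is the image $D$ of a smooth embedding $\Phi$ of the closed unit ball into $\R^3$, such that $\pa D$ has positive Gauss curvature. With the $C^\infty$ topology, these embeddings form a Polish space. A property is \emph{generic} if it holds on a countable intersection of dense open subsets of this space. For \emph{containers of revolution}, we use in the same way the embeddings that commute with the rotations about $e_3$.

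Let $\Pi$ be the orthogonal projector of $L^2(D,\C^3)$ onto the space $\mathcal V^0$ of divergence-free fields tangent to $\pa D$. We set $Jv=ie_3\wedge v$. The Poincar\'e operator is the bounded self-adjoint operator $P=\Pi J\Pi$ on $\mathcal V^0$. Its spectrum is $[-1,1]$, and $\pm1$ are not eigenvalues \cite[section 2]{CV}. Its kernel consists of the steady, or geostrophic, flows. Complex conjugation changes the sign of $P$, so it is enough to study the eigenvalues $\gl\in(0,1)$. Our main results are the following.

\begin{theo}\label{theo:A}
In a generic container of revolution, $P$ has no non-zero eigenvalue. Its spectrum is purely continuous on the orthogonal complement of the geostrophic flows.
\end{theo}

\begin{theo}\label{theo:B}
In a generic container, no eigenvector of $P$ with a non-zero eigenvalue belongs to $C^\infty(\bar D)$.
\end{theo}

\begin{rem}
The containers of Theorem \ref{theo:A} come arbitrarily close, in $C^\infty$, to the ball and to every spheroid. In such a container, a solution $\mathrm e^{itP}u$ that stays bounded in $H^s(D)$ for some $s>0$ is steady, because a precompact orbit lies in the closed span of the eigenvectors. Thus every unsteady flow sends energy to arbitrarily small scales.
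\end{rem}

\subsection{The pressure and the deformations of the container}

We write $a\cdot b$ for the bilinear scalar product, and we use the same letter for a bounded sesquilinear form and for its operator. We also write $T(p)$ for $T(p,p)$. Let $\cH=H^1(D)/\C$ with the norm $\|p\|=\|\nabla p\|_{L^2}$, and let $A=A_\gl=(J-\gl)^{-1}$. The equation $Pu=\gl u$ means that $u=A\nabla p$, where $p\in\cH$ lies in the kernel of the Hermitian form
\begin{equation}\label{eq:T}
T(p,q)=\int_DA\nabla p\cdot\nabla\bar q .
\end{equation}
We call $(\gl,p)$ a \emph{mode} if $p\neq0$. The real part of $A$ is the Lorentzian form
\[
g(\xi)=\frac{\gl^2|\xi|^2-\xi_3^2}{\gl(1-\gl^2)},\qquad\text{and}\qquad \pa_\gl g(\xi)=|A\xi|^2>0 .
\]
The boundary splits into two \emph{caps} $\{|n_3|>\gl\}$, on which $g(n)<0$, a \emph{belt} $\{|n_3|<\gl\}$, and two \emph{tropics} $\{n_3=\pm\gl\}$. The compression of $J-\gl$ to a tangent plane is $B=n_3\,(in\wedge)-\gl$. It is Hermitian, with eigenvalues $\pm n_3-\gl$. A smooth mode satisfies $\nabla_Tp=Bu$ on $\pa D$, where the index $T$ denotes the tangential part.

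We will use the following uniqueness property:
\begin{equation}\label{eq:uniq}
\text{if $Tp=0$ and $p$ is constant on $\pa D$, then $p=0$ in $\cH$.}
\end{equation}
Indeed, the extension of $p$ by this constant solves $\dv A\nabla p=0$ in $\R^3$, and we conclude by Fourier transform.

The embeddings near $\Phi$ are $(\mathrm{id}+X)\circ\Phi$, where $X$ is a small smooth vector field on $\bar D$. We define the matrix $\nabla X$ by $(\nabla X)\xi=\nabla(X\cdot\xi)$ and set $F=I+\nabla X$. Pulled back to $D$, the form of the deformed container is
\[
T_{X,\gl}(p,q)=\int_D\det F\;A_\gl F^{-1}\nabla p\cdot F^{-1}\nabla\bar q .
\]
It extends holomorphically to complex $\gl$ and to complex $X$ that are small in $C^1$. At $X=0$, its derivative in $\gl$ is the kinetic energy $M(p,q)=\int A\nabla p\cdot\overline{A\nabla q}$, which is positive definite. Its derivative in the direction $X$ is
\begin{equation}\label{eq:dot}
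\dot T_X(p,q)=\int_D(\dv X)A\nabla p\cdot\nabla\bar q-A(\nabla X)\nabla p\cdot\nabla\bar q-A\nabla p\cdot(\nabla X)\nabla\bar q .
\end{equation}
Suppose that $Tp=0$ and that $q$ is smooth, and put $\phi=A\nabla q$. Using $T(p,\bar X\cdot\nabla q)=0$, we find $\dot T_X(p,q)=\int\nabla p\cdot(\operatorname{curl}(\bar\phi\wedge X)+X\dv\bar\phi)$. This gives the Hadamard formula
\begin{equation}\label{eq:had}
\dot T_X(p,q)=\int_{\pa D}\nabla_Tp\cdot\big((X\cdot n)\bar\phi-(\bar\phi\cdot n)X\big)+\int_D(X\cdot\nabla p)\dv\bar\phi .
\end{equation}

We now define the two rates to be compared. The \emph{shift of a mode} is
\[
\ell(X)=-\dot T_X(p)/M(p).
\]
The \emph{shift of a ray} is the function
\[
w_X(x,\xi)=\frac{2g(\xi,(\nabla X)\xi)}{|A\xi|^2}\quad\text{on}\quad\mathcal C=\{(x,\xi)\in\bar D\times S^2\mid g(\xi)=0\}.
\]
It equals $-\pa_\xi\omega\cdot(\nabla X)\xi$, where $\omega=|\xi_3|/|\xi|$ is the dispersion relation.

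In the \emph{axisymmetric case}, we use cylindrical coordinates $(r,\varphi,x_3)$ and make three changes. We fix $m\in\mathbb Z$ and replace $\cH$ by its subspace of functions $f(r,x_3)\mathrm e^{im\varphi}$. We allow only axisymmetric fields $X$. We restrict $\mathcal C$ by the condition $\xi\cdot(e_3\wedge x)=0$. Theorems \ref{theo:A} and \ref{theo:B} will be deduced from the following result, which holds in both cases.

\begin{theo}\label{theo:C}
In a generic container, every mode satisfies, for every real field $X$,
\[
\min_{\mathcal C}w_X\le\ell(X)\le\max_{\mathcal C}w_X .
\]
\end{theo}

The simplest application is to the vertical stretching $x_3\mapsto\mathrm e^\sigma x_3$. With $\nabla_h=(\pa_1,\pa_2)$, let
\[
Q_h(p)=\int_D|\nabla_hp|^2,\qquad Q_3(p)=\int_D|\pa_3p|^2,\qquad \cJ(p)=\int_DJ\nabla p\cdot\nabla\bar p .
\]
The form of the stretched container is $\gl\mathrm e^\sigma/(1-\gl^2)$ times
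\begin{equation}\label{eq:stretch}
Q_h+\mu\cJ-\tau Q_3,\qquad\mu=1/\gl,\qquad\tau=\mathrm e^{-2\sigma}(\mu^2-1).
\end{equation}
For $X=x_3e_3$, the function $w_X$ is the constant $-\gl(1-\gl^2)$. This is the value of $d\gl/d\sigma$ that keeps $\tau$ fixed. Differentiating \eqref{eq:stretch}, we find $\dot T_X(p)+w_XM(p)=\cJ(p)$ for every mode. Hence, in a generic container, every mode satisfies
\begin{equation}\label{eq:J}
\ell(x_3e_3)=-\gl(1-\gl^2),\qquad\text{or equivalently}\qquad\cJ(p)=0 .
\end{equation}
In physical terms, the vertical velocity must carry exactly the fraction $(1-\gl^2)/2$ of the energy, as it does in a plane wave.

\section{Singular sequences}

A sequence $q_j\in\cH$ is \emph{singular} if $q_j\to0$ weakly and $\|Tq_j\|\to0$. The next lemma says that such a sequence is described by rays, even near the tropics.

\begin{lemm}\label{lemm:sing}
Every singular sequence has a subsequence with the following property. There is a positive measure $\mathfrak m$ on $\mathcal C$ such that, for every continuous matrix $b(x)$,
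\[
\int_Db\nabla q_j\cdot\nabla\bar q_j\longrightarrow\int_{\mathcal C}b(x)\xi\cdot\xi\,d\mathfrak m .
\]
In particular, $\cJ(q_j)\to0$ and $(\dot T_X+cM)(q_j)\to\int(c-w_X)|A\xi|^2d\mathfrak m$ for $c\in\R$.
\end{lemm}

\begin{proof}
Let $T^H$ be the form \eqref{eq:T} on a half-space $H$ with normal $n$. We claim that, for each $\varepsilon>0$, there is $C_\varepsilon$ independent of $n$ such that
\begin{equation}\label{eq:half}
\|q\|_{\dot H^{1/2}(\pa H)}\le\varepsilon\|\nabla q\|_{L^2}+C_\varepsilon\|T^Hq\| .
\end{equation}
By partial Fourier transform and scaling, it suffices to treat $q=\mathrm e^{i\xi'\cdot x}f(x\cdot n)$ with $\xi'$ a unit tangent vector, the norms being taken on a half-line. If \eqref{eq:half} failed, we would have a sequence bounded in $H^1$ with $f(0)=1$ and $T^Hq\to0$. Its weak limit would be a non-zero $H^1$ solution of the boundary problem, for some $n$ and $\xi'$.

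The polynomial $g(\xi'+\zeta n)$ is real, non-zero and of degree at most $2$. So this solution is a multiple of $\mathrm e^{i\xi\cdot x}$, where $\xi=\xi'+\zeta n$ and $\zeta\notin\R$. The vector $u=A\xi$ satisfies $u\cdot\xi=u\cdot n=0$. Hence $u=c\,e$, where $e=n\wedge\xi'$ is real. Multiplying $\xi=(J-\gl)u$ by $e$ gives $\gl c=0$. Then $\xi=0$, which is absurd. This proves \eqref{eq:half}.

Let us normalise $q_j$ to have mean zero, and take a smooth partition $\sum\chi_k^2=1$ of $\bar D$ with supports of diameter $\varrho$. The commutators with the $\chi_k$ are compact. Therefore $T(\chi_kq_j)\to0$. For the same reason, up to $o(1)$, the squared norms of $q_j$ in $H^1(D)$ and $H^{1/2}(\pa D)$ are the sums of those of the $\chi_kq_j$. Flattening the boundary changes the coefficients by $O(\varrho)$, so \eqref{eq:half} gives
\[
\limsup\|q_j\|_{H^{1/2}(\pa D)}\le C(\varepsilon+C_\varepsilon\varrho).
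\]
Thus the traces tend to zero.

Subtracting their harmonic extensions, we may assume that $q_j\in H^1_0(D)$. We extend $q_j$ by zero, and then $\dv A\nabla q_j\to0$ in $H^{-1}(\R^3)$. Let $\mathfrak m$ be the microlocal defect measure of a subsequence of $q_j$ in $H^1$. By the localisation principle \cite{Ge,Ta}, it is carried by $g(\xi)=0$. In the axisymmetric case, $\pa_\varphi q_j=imq_j\to0$ in $L^2$, which gives the additional condition on the support. The last assertion follows from \eqref{eq:dot}.
\end{proof}

\section{Eigenvalues that survive all deformations}

\subsection{Stable embeddings}

We call $\Phi$ \emph{stable} if, for every mode $(\gl,p)$ of $\Phi$ and every sequence $\Phi_j\to\Phi$, there are modes $(\gl_j,p_j)$ of $\Phi_j$ with $\gl_j\to\gl$ and $p_j\to p$ in norm.

\begin{lemm}\label{lemm:stable}
The stable embeddings are generic. At a stable embedding, all the modes of frequency $\gl$ have the same shift $\ell$, and $\dot T_X+\ell(X)M$ vanishes on $\ker T\times\ker T$.
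\end{lemm}

\begin{proof}
We pull everything back to the unit ball. For an integer $\nu\ge2$, let $\Sigma_\nu(\Phi)$ be the set of pairs $(\gl,p)$ with $1/\nu\le\gl\le1-1/\nu$, $\|p\|\le1$ and $Tp=0$. With the weak topology on $p$, this is a closed subset of a fixed compact metrisable space. It depends upper semicontinuously on $\Phi$. By Fort's theorem \cite{Fo}, such a map is continuous at the points of a dense $G_\delta$ set. A point of continuity of all the $\Sigma_\nu$ is stable, since a sequence in the unit ball that converges weakly to a unit vector converges in norm.

Let $\Phi$ be stable and $p,p'\in\ker T$. Choose modes $(\gl_j,p_j)\to(\gl,p)$ for the deformations $X/j$. We have $(T_{X/j,\gl_j}-T)(p_j,p')=0$. The choice $p'=p$ shows that $j(\gl_j-\gl)$ tends to the shift $\ell(X)$ of $p$. Then $(\dot T_X+\ell(X)M)(p,p')=0$ for all $p'$. So every vector of $\ker T$ is an eigenvector of the restriction of $\dot T_X$ relative to $M$, and this restriction is scalar.
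\end{proof}

We will prove Theorem \ref{theo:C} for every stable embedding. \emph{From now until the end of Section \ref{sec:C}, we assume that it fails for one of them.} Replacing $X_0$ by $-X_0$ if necessary, we then have a stable embedding, an eigenvalue $\gl$ and a real field $X_0$ with
\begin{equation}\label{eq:viol}
\ell_0:=\ell(X_0)>\max_{\mathcal C}w_{X_0}.
\end{equation}
We set $\cN=\ker T$ and $S=\dot T_{X_0}+\ell_0M$. By Lemma \ref{lemm:sing}, there is $c>0$ such that
\begin{equation}\label{eq:pos}
\liminf\big(S(q_j)-4c\|q_j\|^2\big)\ge0\quad\text{for every singular sequence.}
\end{equation}
An infinite orthonormal sequence in $\cN$ would be singular, whereas $S$ vanishes on $\cN$. So $k=\dim\cN$ is finite. Among all the stable embeddings and eigenvalues for which \eqref{eq:viol} holds for some field, we choose one with $k$ minimal.

We write $\Pi^\perp$ for the projector onto $\cN^\perp$, and $L^\perp$ for the compression of an operator $L$ to $\cN^\perp$. There is a constant $C$ such that
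\begin{equation}\label{eq:mourre}
S(q)\ge3c\|q\|^2-C\|T^\perp q\|^2\qquad(q\in\cN^\perp).
\end{equation}
Otherwise, we would find unit vectors $q_j\in\cN^\perp$ with $Tq_j\to0$ and $S(q_j)\le3c$. They would form a singular sequence, contradicting \eqref{eq:pos}.

\begin{lemm}\label{lemm:persist}
For every $X$ in a neighbourhood $\cU$ of $0$ in $C^\infty$, there are a number $\gl(X)$ and a linear map $Y_X:\cN\to\cN^\perp$ such that
\[
T_{X,\gl(X)}(a+Y_Xa)=0\qquad(a\in\cN).
\]
As $X,X'\to0$, we have $\gl(X)\to\gl$, $\|Y_X\|\to0$ and
\begin{equation}\label{eq:lip}
\gl(X')-\gl(X)=\ell(X'-X)+o(1)\|X'-X\|_{C^1}.
\end{equation}
\end{lemm}

\begin{proof}
First let $X\to0$ through stable embeddings. By the stability of $\Phi$, there are modes of $X$ converging to a given mode of frequency $\gl$. Let $\gl(X)$ be their frequency and $\cN_X$ the corresponding eigenspace. Their shifts converge to $\ell$, so the strict inequality \eqref{eq:viol} persists. By minimality, $\dim\cN_X\ge k$.

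By Lemma \ref{lemm:stable}, a form that converges in norm to $S$ vanishes on $\cN_X$. Hence unit vectors $q_j\in\cN_{X_j}$, with $X_j\to0$, satisfy $Tq_j\to0$ and $S(q_j)\to0$. A weak limit $q$ of them lies in $\cN$, and $q_j-q$ is singular with $S(q_j-q)\to0$. So $q_j\to q$ by \eqref{eq:pos}. It follows that $\cN_X$ has dimension $k$ and is the graph of a map $Y_X$ with $\|Y_X\|\to0$.

For a general small $X$, we approximate it by stable ones and take weak limits of $\gl(\cdot)$ and $Y$. Finally, \eqref{eq:lip} follows by expanding the identity
\[
(T_{X',\gl(X')}-T_{X,\gl(X)})(a+Y_{X'}a,\;a+Y_Xa)=0.\qedhere
\]
\end{proof}

\subsection{Holomorphic continuation}

We consider the lines $X(z)=X_1+zX_2$, where $X_1,X_2$ are real smooth fields and $X(s)\in\cU$ for real $|s|\le2R$. In this subsection, $o(1)$ denotes a quantity that is arbitrarily small when $\cU$, $R$ and $\|X_2-X_0\|_{C^1}$ are small enough. The constants are uniform for such lines.

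\begin{lemm}\label{lemm:holo}
If $\cU$, $R$ and $\|X_2-X_0\|_{C^1}$ are small enough, then $s\mapsto\gl(X(s))$ extends to a holomorphic function $\gl(z)$ on $|z|<2R$. The operator $T(z)=T_{X(z),\gl(z)}$ satisfies
\begin{equation}\label{eq:res}
\|T(z)^{\perp\,-1}\|\le C/|\mathrm{Im}\,z| ,
\end{equation}
and $T(s)^\perp$ is injective for all real $s$ outside a countable set.
\end{lemm}

\begin{proof}
Write $z=s+i\delta$ with $\delta\neq0$, and fix $\varepsilon>0$ with $\varepsilon\|M\|\le c$. For $|\zeta|\le\varepsilon$, put $\Lambda=\gl(X(s))+\delta(i\ell_0+\zeta)$. Taylor's formula gives
\[
L:=T_{X(z),\Lambda}=T(s)+\delta\big(iS+\zeta M+o(1)\big),
\]
where $T(s)$ is self-adjoint. For $q\in\cN^\perp$, inequality \eqref{eq:mourre} yields
\[
|\mathrm{Im}\,L(q)|\ge|\delta|\big(c\|q\|^2-C\|L^\perp q\|^2\big).
\]
Hence $|\delta|\,\|q\|\le C\|L^\perp q\|$. The same holds for the adjoint, so $L^\perp$ is invertible and $\delta L^{\perp\,-1}$ is bounded.

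Moreover, $\delta L^{\perp\,-1}$ tends weakly to zero when the small parameters do. Indeed, any weak limit $q$ of $\delta L^{\perp\,-1}f$ satisfies $T^\perp q=0$, and so $q=0$.

Let $E(z,\Lambda)$ be the Schur complement of $L^\perp$ in $L$. It is a holomorphic form on $\cN$. For arbitrary lifts $\tilde a\in a+\cN^\perp$ and $\tilde a'\in a'+\cN^\perp$, it is given by
\[
E(a,a')=L(\tilde a,\tilde a')-\big\langle L^{\perp\,-1}\Pi^\perp L\tilde a,\;\Pi^\perp L^*\tilde a'\big\rangle .
\]
We take the lifts given by $Y_{X(s)}$, which are annihilated by $T(s)$. The last term is then $o(1)\delta$ by the weak convergence above. Since $S$ vanishes on $\cN\times\cN$, we obtain
\[
E=\delta\big(\zeta M|_{\cN}+o(1)\big)\qquad\text{uniformly for }|\zeta|\le\varepsilon .
\]
By Rouch\'e's theorem, $\det E$ has exactly $k$ zeros in $|\zeta|\le\varepsilon$, and they lie in $|\zeta|<\varepsilon/2$. Let $\gl(z)$ be the mean of the corresponding values of $\Lambda$. This function is holomorphic for $\delta\ne0$, and $\gl(z)=\gl(X(s))+O(\delta)$. By Morera's theorem, it is holomorphic on the whole disc. It also corresponds to a value $|\zeta|<\varepsilon/2$, which proves \eqref{eq:res}.

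By \eqref{eq:lip}, the difference quotients of $T(s)$ are equal to $S+o(1)$. Let $q$ and $q'$ be unit vectors in the kernels of $T(s)^\perp$ and $T(s')^\perp$, with $s\ne s'$. Then $S(q,q')=o(1)$, whereas $S(q)\ge2c$ by \eqref{eq:mourre}. So $\|q-q'\|$ is bounded from below. The last assertion follows from the separability of $\cH$.
\end{proof}

\begin{lemm}\label{lemm:cauchy}
Let $\varrho\le R$, and let $G$ be holomorphic near $|z|\le\varrho$ with values in $\cN^\perp$. Assume that, for all $s\in[-\varrho,\varrho]$ outside a countable set, the equation $T(s)^\perp y_s=G(s)$ has a solution, and that $\sup\|y_s\|<\infty$. Then $y(z)=T(z)^{\perp\,-1}G(z)$ extends holomorphically to $|z|<\varrho$, and
\[
\|y(z)\|\le\frac C\varrho\,\sup_{|z'|\le\varrho}\|G(z')\|\qquad(|z|\le\varrho/2).
\]
The constant $C$ does not depend on $\sup\|y_s\|$.
\end{lemm}

\begin{proof}
For $z=s+i\delta$ we have $T(z)^\perp(y(z)-y_s)=O(\delta)$. By \eqref{eq:res}, $y$ is bounded on both half-discs. As $\delta\to0$, the weak limits of $y(z)-y_s$ lie in $\ker T(s)^\perp$, which is trivial for almost every $s$. So the two boundary values of $y$ agree almost everywhere, and $y$ is holomorphic by Morera's theorem.

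On the circle $|z|=\varrho$ we have $|z^2-\varrho^2|=2\varrho|\mathrm{Im}\,z|$. The estimate follows from \eqref{eq:res} and the maximum principle applied to $(z^2-\varrho^2)y(z)$.
\end{proof}

\subsection{The response to a deformation}

The following estimate is the key point. Its constant does not depend on the higher derivatives of $X$, although the neighbourhood $\cU$ does.

\begin{prop}\label{prop:key}
Let $p\in\cN\setminus0$. There are a compact set $\mathcal K\subset\cH$ and a constant $C$ such that, for all smooth complex fields $X$ and all $q\in\cH$,
\begin{equation}\label{eq:key}
\big|(\dot T_X+\ell(X)M)(p,q)\big|\le C\,\|Tq\|\,\sup_{f\in\mathcal K}\big\|\,|\nabla X|\,\nabla f\big\|_{L^2}.
\end{equation}
\end{prop}

\begin{proof}
By linearity, we may assume that $X$ is real. On any line as above, we apply Lemma \ref{lemm:cauchy} with $G=-\Pi^\perp T(z)p$ and $y_s=Y_{X(s)}p$. We obtain a bounded holomorphic function $p(z)\in p+\cN^\perp$. It equals $p+y_s$ for almost every real $s$, so $T(z)p(z)=0$ identically. From now on, $T(z)$ and $p(z)$ refer to the line $zX_0$. We have $p(0)=p$, because $T^\perp$ is injective.

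Choose $\varepsilon>0$ so small that $X_2=X_0+\varepsilon X$ is an allowed direction. For real $|s|\le R$, consider the line $sX_0+zX_2$, on a disc whose radius depends on $X$ but not on $s$. If $T(s)^\perp$ is injective, then the holomorphic eigenvector of this line equals $p(s)$ at $z=0$. We differentiate its equation at $z=0$, subtract the derivative of $T(s)p(s)=0$, and divide by $\varepsilon$. This gives $v_s\in\cN^\perp$ and $l(s)\in\R$ with
\begin{equation}\label{eq:lin}
T(s)v_s=-\big(\pa_XT+l(s)\pa_\gl T\big)p(s).
\end{equation}
Here $\pa_XT$ and $\pa_\gl T$ are the partial derivatives at $(sX_0,\gl(s))$. By Cauchy's estimate, $v_s$ is bounded uniformly in $s$.

Pairing \eqref{eq:lin} with $p(s)$ shows that $l(s)$ is the restriction of
\[
l(z)=-\frac{\pa_XT\big(p(z),p(\bar z)\big)}{\pa_\gl T\big(p(z),p(\bar z)\big)} .
\]
The denominator is bounded from below on a disc $|z|\le\varrho$ that does not depend on $X$, and $l(0)=\ell(X)$. Let $\mathcal K=\{p(z)\mid|z|\le\varrho\}$. On this disc, the right-hand side of \eqref{eq:lin} is holomorphic, and its norm is at most $C\sup_{\mathcal K}\|\,|\nabla X|\nabla f\|_{L^2}$. Lemma \ref{lemm:cauchy} gives the same bound for $v_0$. Since $(\dot T_X+\ell(X)M)(p,q)=-\langle v_0,Tq\rangle$, the result follows.
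\end{proof}

\section{The proof of Theorem \ref{theo:C}}\label{sec:C}

We test \eqref{eq:key} with a corrugation of the wall and the wave that it radiates.

Let $x_0\in\pa D$ lie off the tropics. The tangent vectors $\xi$ at $x_0$ for which $g(\xi+\zeta n)=0$ has two distinct real roots form a non-empty open set. Let $\psi$ be a real function on $\pa D$, defined near $x_0$, with $\nabla_T\psi$ in this set. Let $\chi$ be a smooth function with small support near $x_0$. In the axisymmetric case, we work near the parallel through $x_0$, which we assume is not a pole. We then take for $\psi$ the arc length along the meridians, and we take $\chi$ of azimuthal number $m$. This $\psi$ is allowed, because $g$ is Lorentzian on vertical planes.

Let $\psi_\pm$ be the two real local solutions of $g(\nabla\psi_\pm)=0$ that equal $\psi$ on $\pa D$. Since $n\cdot A\nabla(\psi_+-\psi_-)\ne0$ on $\pa D$, there are smooth amplitudes $a_\pm$ of small support with
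\[
a_++a_-=\chi,\qquad\sum_\pm a_\pm\,n\cdot A\nabla\psi_\pm=0\qquad\text{on }\pa D .
\]
For large $K$, we set
\[
q_K=\frac1{iK}\sum_\pm a_\pm\mathrm e^{iK\psi_\pm},\qquad\phi=A\nabla q_K .
\]
Then $\dv\phi$ is a sum of two terms $\mathrm e^{iK\psi_\pm}$ with amplitudes bounded in $C^\infty$, and $\phi\cdot n=O(1/K)$. One integration by parts gives $\|Tq_K\|=O(1/K)$. On the boundary, $\phi=\mathrm e^{iK\psi}(b+O(1/K))$, where $b$ is tangent and $Bb=\chi\nabla_T\psi$.

The corrugation is
\[
X_K=K^{-1}\mathrm e^{iK\psi}\,\theta(Kd)\,\chi_1\,n .
\]
Here $d$ is the distance to $\pa D$, the function $\theta$ is a cut-off with $\theta(0)=1$, and $\chi_1$ is a cut-off equal to $1$ on the supports of $a_\pm$. We have extended $\psi$ and $n$ smoothly. The matrices $\nabla X_K$ are uniformly bounded, and the volume of their supports tends to zero. Hence $\ell(X_K)\to0$. Since $\mathcal K$ is compact, \eqref{eq:key} gives
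\begin{equation}\label{eq:small}
\dot T_{X_K}(p,q_K)+\ell(X_K)M(p,q_K)=o(1/K).
\end{equation}

We claim that the second term is $o(1/K)$, except possibly when $x_0$ is one particular point, or lies on one particular parallel. This is clear if $\ell=0$. Otherwise, let $x_*$ be in the support of the distribution $\ell$, and let $x_0$ be distinct from $x_*$, or off its parallel. If the $a_\pm$ have small enough supports, there is a field $X_*$ with $\ell(X_*)\ne0$ that vanishes near these supports. Then \eqref{eq:key}, applied to $X_*$, gives $M(p,q_K)=O(1/K)$. This proves the claim.

In \eqref{eq:had}, the volume term is $o(1/K)$, and the boundary term is $K^{-1}\int\nabla_Tp\cdot\bar b+O(K^{-2})$. So \eqref{eq:small} implies $\int_{\pa D}\nabla_Tp\cdot\bar b=0$. As $\chi$ is arbitrary, we obtain, in the sense of distributions near $x_0$,
\begin{equation}\label{eq:null}
B^{-1}\nabla_Tp\cdot\nabla_T\psi=0 .
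\end{equation}

In the general case, $\nabla_T\psi$ ranges over an open set. So $\nabla_Tp=0$ off the tropics and one point. A function in $H^{1/2}(\pa D)$ cannot jump across a curve, so $p$ is constant on $\pa D$. This contradicts \eqref{eq:uniq}.

In the axisymmetric case, \eqref{eq:null} says that $B^{-1}\nabla_Tp=fe_\varphi$ for some $f$. Thus $\nabla_Tp$ is the tangential part of $-f(ie_r+\gl e_\varphi)$. The azimuthal component gives $f=-imp/(\gl r)$, and the meridional one then gives $dp/p=-(m/\gl)\,dr/r$ along the meridians. Again there are no jumps, so
\[
p=c_0\,r^{-m/\gl}\mathrm e^{im\varphi}\qquad\text{on }\pa D .
\]
If $m=0$, this contradicts \eqref{eq:uniq}. If $m\ne0$, we use $q=r^{|m|}\mathrm e^{im\varphi}$. Its gradient is an eigenvector of $J$, so $A\nabla q$ is a divergence-free non-zero multiple of $\nabla q$. Green's formula turns $T(p,q)=0$ into
\[
c_0\int_{\pa D}r^{|m|-1-m/\gl}\,n_r=0 .
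\]
By convexity, $n_r>0$ off the poles. Hence $c_0=0$, which again contradicts \eqref{eq:uniq}.

So Theorem \ref{theo:C} holds at every stable embedding. \qed

\section{The proof of Theorem \ref{theo:A}}

A generic container of revolution is stable for every $m$, and each eigenspace splits according to $m$. Let $p=f(r,x_3)\mathrm e^{im\varphi}$ be a mode of such a container.

Assume first that $m\ne0$. Integrating by parts, we get
\[
\cJ(p)=m\int_D\frac1r\,\pa_r|p|^2=m\int_{\pa D}\frac{n_r}r\,|p|^2 .
\]
By \eqref{eq:J}, $p$ vanishes on $\pa D$. This contradicts \eqref{eq:uniq}.

Assume now that $m=0$. In the variables $r$ and $t=x_3/\sqrt{\mu^2-1}$, the form $T(p)$ is a positive multiple of $\iint(|p_r|^2-|p_t|^2)\,r\,dr\,dt$ over the meridian section. We use the polynomial field
\[
X=(r^3+3rt^2)\,\pa_r+(t^3+3tr^2)\,\pa_t .
\]
It is conformal for $dr^2-dt^2$. Hence $w_X=0$ on $\mathcal C$, and Theorem \ref{theo:C} gives $\dot T_X(p)=0$.

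On the other hand, $(|p_r|^2-|p_t|^2)\,dr\,dt$ is conformally invariant, so only the weight $r$ varies under the deformation. Thus $\dot T_X(p)$ is a positive multiple of
\[
I=\iint\kappa\,(|p_r|^2-|p_t|^2)\,r\,dr\,dt,\qquad\kappa=r^2+3t^2 .
\]
Let $\Psi=\int_0^rr'p_t\,dr'$ be the Stokes stream function. It satisfies $\Psi_r=rp_t$ and $\Psi_t=rp_r$, and it vanishes on the wall. Moreover, $\|\Psi(r,\cdot)\|_{L^2}=o(r)$ as $r\to0$, so the axis gives no boundary terms below. We obtain
\begin{align*}
I&=\iint\kappa\,(\Psi_t\bar p_r-\Psi_r\bar p_t)=\iint\Psi\,(\kappa_r\bar p_t-\kappa_t\bar p_r)\\
&=\mathrm{Re}\iint\Psi\Big(2\bar\Psi_r-\frac{6t}r\bar\Psi_t\Big)=3\iint\frac{|\Psi|^2}r>0 .
\end{align*}
This contradiction ends the proof. \qed

\section{The proof of Theorem \ref{theo:B}}

We assume that the embeddings having a smooth mode form a non-meagre set. We will find a smooth mode that is circularly polarised on the belt, and then show that this is impossible.

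\subsection{Two smooth modes with the same $\tau$}

Fix a mode $(\gl_*,p_*)$ of a stable embedding $\Phi_*$, and a small $\varepsilon>0$. A mode of a nearby embedding is called \emph{close} if $|\gl-\gl_*|\le\varepsilon$ and $\|p-p_*\|\le\varepsilon$. By stability, every embedding in a neighbourhood $\mathcal O$ of $\Phi_*$ has a close mode. The identity used for \eqref{eq:lip} shows that the close modes of an embedding all have the same frequency, and that this frequency is Lipschitz for the $C^1$ norm.

Every embedding in $\mathcal O$ has a close mode with $\cJ(p)=0$. At stable embeddings, this is \eqref{eq:J}. At the others, we take a weak limit $p$ of such modes $p_j$. The sequence $p_j-p$ is singular, so $\cJ(p)=\lim\cJ(p_j)=0$ by Lemma \ref{lemm:sing}.

\emph{The number $\tau$ of \eqref{eq:stretch}, computed for close modes, is constant along the vertical stretchings that stay in $\mathcal O$.} To see this, let $\sigma_j\to\sigma$. Take close modes $p_j$ with $\cJ(p_j)=0$, and let $p$ be a weak limit. Then $p$ is a close mode and $\cJ(p)=0$, so that $\tau Q_3(p)=Q_h(p)>0$. The identity
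\[
(\tau_j-\tau)\,Q_3(p_j,p)=(\mu_j-\mu)\,\cJ(p_j,p)
\]
gives $\tau_j-\tau=o(\sigma_j-\sigma)$. Hence $d\tau/d\sigma=0$ everywhere.

By separability, countably many choices of $(\Phi_*,\gl_*,p_*,\varepsilon,\mathcal O)$ suffice to make every mode of every stable embedding close, with strict inequalities. For one of these choices, the stable embeddings in $\mathcal O$ with a smooth strictly close mode form a non-meagre set. This set is the projection of a Borel set, so it has the Baire property \cite[theorem 21.6]{Ke}. It is therefore comeagre in some open set. Stretching is a homeomorphism, so this set contains an embedding $\Phi$ together with a small non-trivial stretching of $\Phi$.

Let $D$ be the image of $\Phi$. We have found smooth non-zero functions $p_0,p_1$ on $\bar D$ such that
\[
(Q_h+\mu_i\cJ-\tau Q_3)\,p_i=0,\qquad\cJ(p_i)=0,\qquad\mu_1^2\ne\mu_0^2=1+\tau .
\]
Both embeddings are stable. So, when $D'\to D$, there are solutions $p_i'\to p_i$ of the same equations in $D'$, with parameters $\mu_i'$ and \emph{the same} $\tau'$ for $i=0,1$. Moreover, $\mu_i'-\mu_i=O(\tau'-\tau)$.

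\subsection{Corrugations that do not radiate}

We compute $\tau'$ for a corrugated belt, and we drop the index $i$ for the moment. Let $\mathsf g=\mathrm{diag}(1,1,-\tau)$ and $\mathsf A=\mathsf g+\mu J$. The field $u=\mathsf A\nabla p$ is divergence-free and tangent to $\pa D$. For a tangent vector $\xi$, put $y=n\wedge\xi$ and
\[
\Delta(\xi)=\mathsf g(n)\mathsf g(\xi)-\mathsf g(n,\xi)^2=y_3^2-\tau(y_1^2+y_2^2).
\]
At each point of the belt, $\Delta>0$ on a non-empty open cone. For $\xi$ in this cone, one solution $q=\mathrm e^{i(\xi+\zeta n)\cdot x}$ of $\dv\mathsf A\nabla q=0$ decays into the fluid. It satisfies $n\cdot\mathsf A\nabla q=N(\xi)q$, where $N(\xi)=\sqrt\Delta+\mu y_3$. We have
\begin{equation}\label{eq:G}
-N(\xi)N(-\xi)=G_\mu(\xi):=(\mu^2-1)y_3^2+\tau(y_1^2+y_2^2)>0 .
\end{equation}

Let $\psi$ be a real function on a small patch of the belt, with $\xi=\nabla_T\psi$ in this cone. Since $N\ne0$, the usual WKB construction with a complex phase applies. For a classical symbol $b_K=b_0+O(1/K)$ supported in the patch, it gives a function $v$ satisfying
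\[
\dv\mathsf A\nabla v=0\ \text{ in }D,\qquad n\cdot\mathsf A\nabla v=Kb_K\mathrm e^{\pm iK\psi}\ \text{ on }\pa D,
\]
both modulo $O(K^{-\infty})$ in $C^\infty$. The $C^k$ norms of $v$ grow polynomially in $K$. On $\pa D$, both $v$ and $K^{-1}\nabla v$ are classical symbols times $\mathrm e^{\pm iK\psi}$, and the leading symbol of $v$ is $b_0/N(\pm\xi)$.

\begin{lemm}\label{lemm:corr}
Let $h=\chi\cos K\psi$, where $\chi$ is real, smooth and supported in the patch. Let $D'$ be bounded by $\{x+\eta h(x)n(x)\}$. There is a choice $\eta=\eta(K)>0$ with $\eta=O(K^{-\infty})$ such that, for both $i=0$ and $i=1$,
\[
\tau'-\tau=\frac{\eta^2K}{2Q_3(p)}\int_{\pa D}\chi^2\sqrt\Delta\;\frac{|u\cdot\xi|^2}{G_\mu(\xi)}+o(\eta^2K).
\]
\end{lemm}

\begin{proof}
We extend smooth functions across $\pa D$. The flux through $\pa D'$ of a divergence-free field $U$, written as a density on $\pa D$, is
\[
U\cdot n-\eta\dv_T(hU_T)-\eta^2\dv_T(h^2U^\sharp)+O(\eta^3),
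\]
where $U^\sharp$ is a tangent field built from the first-order jet of $U$. We look for an approximate solution $p^a=p+\eta v_1+\eta^2v_2$, and we write $U_j=\mathsf A\nabla v_j$.

At first order, we solve $U_1\cdot n=\dv_T(hu)$ by the construction above. On $\pa D$, this gives
\[
v_1=\sum_\pm\pm\frac{i\chi\,u\cdot\xi}{2N(\pm\xi)}\,\mathrm e^{\pm iK\psi}+O(1/K).
\]
At second order, $hU_{1,T}+h^2u^\sharp$ is the sum of terms oscillating like $\mathrm e^{\pm2iK\psi}$ and of a non-oscillating term $KZ+O(1)$. We choose $v_2$ to cancel the divergence of the oscillating terms.

Let $e_K=O(K^{-\infty})$ bound the WKB errors in $C^2$ for both values of $i$, and take $\eta=\max(e_K^{1/2},\mathrm e^{-K})$. Then $D'\to D$ in $C^\infty$ and $p^a\to p$. Moreover, $\dv\mathsf A\nabla p^a=o(\eta^2)$ in $D'$, and the flux of $\mathsf A\nabla p^a$ through $\pa D'$ is $-\eta^2(K\dv_TZ+O(1))$. We test with the exact solution $p'$, which tends to $p$ in $H^1$. This gives
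\[
(\tau'-\tau)Q_3(p^a,p')-(\mu'-\mu)\cJ(p^a,p')=\eta^2K\int_{\pa D}Z\cdot\nabla_T\bar p+o(\eta^2K).
\]
Since $\cJ(p)=0$, the left-hand side is $(\tau'-\tau)(Q_3(p)+o(1))$.

It remains to compute the integral. As $\mathsf A$ is Hermitian and $u$ is tangent, we have $U_1\cdot\nabla\bar p=\nabla_Tv_1\cdot\bar u$. The normal part of the left-hand side contributes $\int h\dv_T(hu)\,\pa_n\bar p=O(1)$. Therefore
\begin{align*}
K\int_{\pa D}Z\cdot\nabla_T\bar p&=\int_{\pa D}h\,\nabla_Tv_1\cdot\bar u+O(1)\\
&=-\frac K4\int_{\pa D}\chi^2|u\cdot\xi|^2\Big(\frac1{N(\xi)}+\frac1{N(-\xi)}\Big)+O(1).
\end{align*}
We conclude with \eqref{eq:G}.
\end{proof}

The number $\tau'$ is the same for $i=0,1$, and $\chi,\psi$ are arbitrary. Hence, at each point of the belt,
\[
Q_3(p_1)\,|u_0\cdot\xi|^2\,G_{\mu_1}(\xi)=Q_3(p_0)\,|u_1\cdot\xi|^2\,G_{\mu_0}(\xi).
\]
This holds on an open cone, so it is an identity between real polynomials on the tangent plane. The forms $G_{\mu_0}$ and $G_{\mu_1}$ are positive definite and not proportional, so they are coprime. Thus $|u_0\cdot\xi|^2$ is a multiple of $G_{\mu_0}(\xi)=\tau|\xi|^2$. This means that
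\begin{equation}\label{eq:circ}
u_0\cdot u_0=0\qquad\text{on the belt.}
\end{equation}

\subsection{End of the proof}

We now write $p=p_0$ and $u=A\nabla p$, which is a multiple of $u_0$. On $\pa D$, we split $u=u_++u_-$ according to the eigenvalues $\pm1$ of $in\wedge$. Then
\[
(\nabla_Tp)_\pm=(\pm n_3-\gl)\,u_\pm .
\]
For the conformal structure of $\pa D$, these two components are $\pa p$ and $\bar\pa p$, in some order. By \eqref{eq:circ}, at least one of them vanishes at each point of the belt. So $\pa p$ is holomorphic where it is non-zero, and $\bar\pa p$ is antiholomorphic where it is non-zero. By Rad\'o's theorem, these properties hold on the whole belt. Each of the two components vanishes on one tropic, and so it vanishes identically. Hence $u=0$ on the belt.

By \eqref{eq:had}, we have
\[
\ell(X)=-\frac1{M(p)}\int_{\pa D}(X\cdot n)\,\rho,\qquad\rho=Bu\cdot\bar u .
\]
We have just seen that $\rho=0$ on the belt. Let us show that $\rho\ge0$ on the caps.

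Let $f$ be real, smooth and supported in a cap. Extend $f$ and $n$ so that they are constant along the normals, and define $V$ by $V\cdot\xi=g(n,\xi)/g(n)$. Let $\theta\ge0$ be a cut-off on $[0,\infty)$ with $\theta(0)=1$ and $\theta'\le-\theta$. The field $X=f^2\theta(d/\varepsilon)V$ satisfies $X\cdot n=f^2$ on $\pa D$. Moreover,
\[
g(\xi,(\nabla X)\xi)=-\frac{f^2\theta'}\varepsilon\,\frac{g(n,\xi)^2}{g(n)}+O(\theta|f|).
\]
On a cap, $g(n)<0$, and $g(n,\xi)\ne0$ for every non-zero null vector $\xi$. Therefore $w_X\le\theta\,(C|f|-cf^2/\varepsilon)\le C'\varepsilon$. Theorem \ref{theo:C} gives $\ell(X)\le C'\varepsilon$, while $\ell(X)$ does not depend on $\varepsilon$. Hence $\int f^2\rho\ge0$, as claimed.

Finally, put the origin inside $D$ and take the dilation $X=x$. By \eqref{eq:dot}, $\dot T_X=T$, so $\int(x\cdot n)\rho=0$. Since $x\cdot n>0$ and $\rho\ge0$, we get $\rho=0$ everywhere. Then $\ell=0$, which contradicts \eqref{eq:J}. \qed

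\section{Perspectives}

The following questions are left open.

\begin{enumerate}
\item Does a generic container without symmetry have no mode of finite energy? Such a mode would be non-smooth and would satisfy Theorem \ref{theo:C}, in particular \eqref{eq:J}. Our proof needs smoothness in Lemma \ref{lemm:corr}, where the shift to be detected is smaller than any power of $1/K$.

\item How does the continuous spectrum of Theorem \ref{theo:A} split into its absolutely continuous and singular parts?

\item Do Theorems \ref{theo:A} and \ref{theo:B} hold for containers with an inner core? The sign of $n_r$ and of $x\cdot n$ is then lost. Exact spherical shells do carry smooth toroidal modes \cite{RGV}.

\item Baire category says nothing about measure. In a finite-dimensional family of containers of revolution through a spheroid, does a given polynomial mode survive for a set of parameters of positive measure?
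\end{enumerate}

For stably stratified fluids without rotation, the analogue of \eqref{eq:J} holds automatically, because stretching the container only rescales the spectrum. Removing internal gravity modes would thus require other deformations, such as the cubic field used above for $m=0$.

\begin{thebibliography}{99}

\bibitem{AHS} S. Agmon, I. Herbst and E. Skibsted, Perturbation of embedded eigenvalues in the generalized $N$-body problem. \emph{Comm. Math. Phys.} \textbf{122} (1989), 411--438.

\bibitem{AC} J. Aguilar and J.-M. Combes, A class of analytic perturbations for one-body Schr\"odinger Hamiltonians. \emph{Comm. Math. Phys.} \textbf{22} (1971), 269--279.

\bibitem{BR} G. Backus and M. Rieutord, Completeness of inertial modes of an incompressible inviscid fluid in a corotating ellipsoid. \emph{Phys. Rev. E} \textbf{95} (2017), 053116.

\bibitem{Br} G. H. Bryan, The waves on a rotating liquid spheroid of finite ellipticity. \emph{Phil. Trans. R. Soc. A} \textbf{180} (1889), 187--219.

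\bibitem{CdV} Y. Colin de Verdi\`ere, Pseudo-laplaciens II. \emph{Ann. Inst. Fourier} \textbf{33} (1983), 87--113.

\bibitem{CS} Y. Colin de Verdi\`ere and L. Saint-Raymond, Attractors for two-dimensional waves with homogeneous Hamiltonians of degree 0. \emph{Comm. Pure Appl. Math.} \textbf{73} (2020), 421--462.

\bibitem{CV} Y. Colin de Verdi\`ere and J. Vidal, The spectrum of the Poincar\'e operator in an ellipsoid. arXiv:2305.01369.

\bibitem{dRMS} R. del Rio, N. Makarov and B. Simon, Operators with singular continuous spectrum II. Rank one operators. \emph{Comm. Math. Phys.} \textbf{165} (1994), 59--67.

\bibitem{DWZ} S. Dyatlov, J. Wang and M. Zworski, Mathematics of internal waves in a 2D aquarium. arXiv:2112.10191.

\bibitem{DZ} S. Dyatlov and M. Zworski, Microlocal analysis of forced waves. \emph{Pure Appl. Anal.} \textbf{1} (2019), 359--384.

\bibitem{Fo} M. K. Fort, Points of continuity of semi-continuous functions. \emph{Publ. Math. Debrecen} \textbf{2} (1951), 100--102.

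\bibitem{Ge} P. G\'erard, Microlocal defect measures. \emph{Comm. Partial Differential Equations} \textbf{16} (1991), 1761--1794.

\bibitem{Go} A. Ya. Gordon, Pure point spectrum under 1-parameter perturbations and instability of Anderson localization. \emph{Comm. Math. Phys.} \textbf{164} (1994), 489--505.

\bibitem{Gr} H. P. Greenspan, \emph{The theory of rotating fluids}. Cambridge University Press, 1968.

\bibitem{Iv} D. Ivers, Enumeration, orthogonality and completeness of the incompressible Coriolis modes in a tri-axial ellipsoid. \emph{Geophys. Astrophys. Fluid Dyn.} \textbf{111} (2017), 333--354.

\bibitem{JW} M. J\'ez\'equel and J. Wang, Stationary internal waves in a two-dimensional aquarium at low viscosity. arXiv:2601.07391.

\bibitem{Ke} A. S. Kechris, \emph{Classical descriptive set theory}. Springer, 1995.

\bibitem{Mo} E. Mourre, Absence of singular continuous spectrum for certain self-adjoint operators. \emph{Comm. Math. Phys.} \textbf{78} (1981), 391--408.

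\bibitem{Ra} J. Ralston, On stationary modes in inviscid rotating fluids. \emph{J. Math. Anal. Appl.} \textbf{44} (1973), 366--383.

\bibitem{RGV} M. Rieutord, B. Georgeot and L. Valdettaro, Inertial waves in a rotating spherical shell: attractors and asymptotic spectrum. \emph{J. Fluid Mech.} \textbf{435} (2001), 103--144.

\bibitem{Si} B. Simon, Operators with singular continuous spectrum I. General operators. \emph{Ann. of Math.} \textbf{141} (1995), 131--145.

\bibitem{SR} K. Stewartson and J. A. Rickard, Pathological oscillations of a rotating fluid. \emph{J. Fluid Mech.} \textbf{35} (1969), 759--773.

\bibitem{Ta} L. Tartar, H-measures, a new approach for studying homogenisation, oscillations and concentration effects in partial differential equations. \emph{Proc. Roy. Soc. Edinburgh A} \textbf{115} (1990), 193--230.

\bibitem{Wa} J. Wang, Dynamics of resonances for 0th order pseudodifferential operators. \emph{Comm. Math. Phys.} \textbf{391} (2022), 643--668.

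\end{thebibliography}

\end{document}
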